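\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}{Assumption}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
\newcommand{\BB}{\mathbb B}\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\Id}{\mathrm{Id}}\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Sharp asymptotics for invariant measures and transition times of
stochastic Burgers and Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
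\maketitle

\begin{abstract}
We obtain small noise asymptotics beyond the logarithmic scale for the stochastic
Burgers equation on $(0,1)$, with space-time white or rougher noise, and for the
stochastic Navier--Stokes equation in a bounded planar domain. These systems are
not reversible and their invariant measures are not explicit. When a stable
equilibrium attracts the deterministic dynamics, we prove a complete asymptotic
expansion of the stationary probability that an analytic observable exceeds a
given level. When the dynamics is bistable, we prove an Eyring--Kramers law for the
transition time and find the asymptotic ratio of the masses of the two wells. We
assume neither smoothness of the quasi-potential nor uniqueness or nondegeneracy
of the instantons. For nondegenerate instantons the leading constants are given by
Fredholm determinants.

\medskip\noindent
{\bf MSC2020 subject classifications:} Primary 60H15, 60F10; secondary 37L55, 41A60.
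\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the exact size, as $\epsilon\to0$, of rare events for the
stochastic Burgers equation
\begin{equation}\label{sbe}
\partial_tu=\Delta u+\tfrac12D(u^2)+\sqrt{\epsilon Q}\,\partial_tW,
\qquad u(t,0)=u(t,1)=0 .
\end{equation}
Here $\partial_tW$ is space-time white noise on $(0,1)$ and $Q$ is a fixed
covariance, for instance $(-\Delta)^\alpha$ with $\alpha<1/2$. The proofs also
cover forced versions of \eqref{sbe} and the two-dimensional Navier--Stokes
equation.

On the logarithmic scale, invariant measures $\nu_\epsilon$ are described by the
quasi-potential $U$ of Freidlin and Wentzell \cite{FW}. Large deviations principles
(LDP) of this kind were proved for reaction-diffusion equations by Sowers
\cite{Sow} and by Cerrai and R\"ockner \cite{CR}, for the Navier--Stokes equation
by Brze\'zniak and Cerrai \cite{BC}, and for wave equations with several
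equilibria by Martirosyan \cite{Mar}. Bai, Feng and Zhao \cite{BFZ1} treated
\eqref{sbe} with trace class covariances approaching $(-\Delta)^\alpha$,
$0\le\alpha<1/2$. In \cite{BFZ2} they removed this regularisation.

An LDP determines a probability only up to a factor $e^{o(1)/\epsilon}$. For
gradient systems this factor is well understood, because the invariant measure is
a Gibbs measure. See \cite{GST} for expansions of such measures, and
\cite{BEGK,BG,Bar} for the Eyring--Kramers law in finite and infinite dimension.
The Eyring--Kramers law is also known for non-reversible diffusions in
$\mathbb R^d$ which preserve a given Gibbs measure \cite{LM,LS}. Without a Gibbs
measure, the finite-dimensional expansions of Sheu \cite{Sheu} and Day \cite{Day}
hold in regions where $U$ is smooth, and the transition rate formula of Bouchet and
Reygner \cite{BR} was derived formally, also for smooth $U$. Such smoothness often
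fails \cite{MS}. For fluid equations, prefactors have been computed by formal
expansions around optimal paths, or \emph{instantons} \cite{SGG,STGS,GSV}. Rigorous
Laplace expansions for non-gradient SPDEs, such as that of Friz and Klose \cite{FK},
concern a bounded time interval. We know of no earlier sharp result for the
invariant measure or the transition times of a non-gradient SPDE without a Gibbs
structure.

Our first result, Theorem \ref{thm:inv}, concerns a real-analytic observable $F$,
such as the energy or a Fourier coefficient, and a regular value $z>F(0)$. With
$I=\inf_{F\ge z}U$, it gives an expansion of $\nu_\epsilon(F\ge z)$ to all orders,
whose first term is
\[
\nu_\epsilon(F\ge z)\sim C\,\epsilon^{1/2-\kappa}|\log\epsilon|^m e^{-I/\epsilon},
\qquad C>0,\quad \kappa\in\mathbb Q_{\ge0},\quad m\in\mathbb N_0 .
\]
For \eqref{sbe} and for the unforced Navier--Stokes equation, no hypothesis on the
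dynamics or on the instantons is needed. In particular, the theorem applies at
caustics and when there is a continuum of instantons.

Our second result, Theorem \ref{thm:EK}, is an Eyring--Kramers law for bistable
equations. The transition time is asymptotically exponential, and its inverse mean
has a sharp equivalent of the same form. If the optimal control $h$ is unique up to
time shifts and nondegenerate, the inverse mean is equivalent to
\[
\frac{\|\dot h\|}{2\pi\|h\|}\,{\det}'(\Id-\cS_h)^{-1/2}\,e^{-\|h\|^2/2\epsilon},
\]
where $\cS_h$ is a trace class operator describing the curvature of the set of
controls that lead to the saddle. The theorem also gives the ratio of the masses
which $\nu_\epsilon$ assigns to the two wells. Its hypotheses hold for \eqref{sbe}
with an added term $\mu u$, $\pi^2<\mu<4\pi^2$.

The difficulty is that both problems involve an infinite time interval, on which
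the noise is unbounded. So the solution is not, a priori, a smooth function of the
noise. We use Gaussian isoperimetry to show that, up to a negligible event, the
noise on a long window is one control of nearly minimal energy plus a uniformly
small error. We then cut off the noise far from that control. The cut-off solution,
and its signed distance to the random stable manifold of the saddle, are smooth
functions on one fixed Wiener space. They are analytic in the Cameron--Martin
directions. Both problems then become instances of one Gaussian integral. To
evaluate it we combine the Laplace method of Ben Arous \cite{BA}, a
finite-dimensional reduction in the spirit of Bolthausen \cite{Bol}, and resolution
of singularities \cite{AGV}. The curvature determinant is the one in Breitung's
formula \cite{Bre}, and the factor $\|\dot h\|$ is the zero mode factor familiar
from Langer's work \cite{Lan}.

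We treat only additive noise for which the solution is a function. For the
Navier--Stokes equation, bistability is a hypothesis. We identify $\kappa$, $m$ and
$C$ only in the nondegenerate case.

Section \ref{sec:pre} rewrites the equations as a Markov chain with Gaussian inputs
and gives the exponential estimates. Section \ref{sec:lap} evaluates the Gaussian
integral. Section \ref{sec:loc} studies the skeleton equation near equilibria. The
two main theorems are stated and proved in Sections \ref{sec:inv} and \ref{sec:EK}.
The appendix verifies bistability for the Burgers example.

\section{Preliminaries}\label{sec:pre}

\subsection{The equations}
In the Burgers case, $\mathcal D=(0,1)$, $H=L^2(\mathcal D)$, $A=-\Delta$ with
Dirichlet conditions, and $B(u,v)=\frac12D(uv)$. In the Navier--Stokes case,
$\mathcal D$ is a smooth bounded planar domain, $H$ is the usual space of square
integrable solenoidal fields, $A$ is the no-slip Stokes operator with any positive
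viscosity, and $B(u,v)$ is the Leray projection of
$-\frac12\operatorname{div}(u\otimes v+v\otimes u)$. Let $V=D(A^{1/2})$ and
$E=H\cap L^4$, with the $L^4$ norm. In both cases $B$ is symmetric and
\begin{equation}\label{B}
\|B(u,v)\|_{V^*}\le C\|u\|_E\|v\|_E,\qquad \langle B(v,v),v\rangle=0,\qquad
\|v\|_E^2\le C\|v\|_H\|v\|_V .
\end{equation}
We study
\begin{equation}\label{spde}
du+Au\,dt=\cN(u)\,dt+\sqrt{\epsilon Q}\,dW,\qquad \cN(u)=B(u,u)+\mathsf Lu+f .
\end{equation}
Here $W$ is a cylindrical Wiener process, $f\in V^*$, and $\mathsf L\in L(H,V^*)$
satisfies $\langle \mathsf Lv,v\rangle\le\frac12\|v\|_V^2$. Let $(e_k)$ be an
orthonormal eigenbasis of $A$, with eigenvalues $\lambda_k$. The following
assumption is in force throughout.

\begin{condition}\label{a:noise}
$Qe_k=q_ke_k$ with $q_k>0$, and $\sum_kq_k\lambda_k^{-1}|e_k|^2\in L^2(\mathcal D)$.
\end{condition}

For Burgers this means $\sum q_kk^{-2}<\infty$, which is the well-posedness
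condition of \cite{BFZ1}. For Navier--Stokes it suffices that
$\sum q_k\lambda_k^{-1/2}<\infty$. The skeleton equation is
\begin{equation}\label{skel}
u'+Au=\cN(u)+Q^{1/2}h,\qquad h\in\cH:=L^2(\mathbb R;H).
\end{equation}
We write $\|h\|$ for the norm of $\cH$ and $\theta_th=h(t+\cdot)$. Constants
$c,C>0$ do not depend on $\epsilon$, and $\epsilon$ is always small.

\subsection{The time-one map}
For $n\in\mathbb Z$ put $Z_n(t)=\int_n^{n+t}e^{-(n+t-r)A}Q^{1/2}dW(r)$ and
$\zeta_n=(Z_n,Z_n(1))$. By Assumption \ref{a:noise}, the $\zeta_n$ are i.i.d.\
Gaussian elements of $L^4(0,1;E)\times H$. Their Cameron--Martin space is
$\cH_0=L^2(0,1;H)$, embedded by replacing $dW$ with $h\,dr$. This embedding is
compact. Let $\cE$ be the closure of $\cH_0$, with norm given by
\[
|(Z,Z^1)|^4=\int_0^1\|Z\|_E^4\,dt+\|Z^1\|_H^4 .
\]
For $x\in H$ and $\zeta=(Z,Z^1)\in\cE$ define
\[
M(x,\zeta)=y(1)+Z^1,\qquad\text{where}\quad y'+Ay=\cN(y+Z),\quad y(0)=x .
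\]
An \emph{orbit with inputs} $w=(w_n)$ is a sequence with $u_{n+1}=M(u_n,w_n)$. At
integer times, solutions of \eqref{spde} are orbits with inputs
$w^\epsilon=(\sqrt\epsilon\,\zeta_n)$. Solutions of \eqref{skel} are orbits with
inputs $h=(h_n)\in\ell^2(\mathbb Z;\cH_0)=\cH$.

\begin{proposition}\label{p:M}
\begin{enumerate}
\item[(i)] $M:H\times\cE\to H$ is well defined and real-analytic.
\item[(ii)] $\|M(x,\zeta)\|_H\le e^{C|\zeta|^4}\big(e^{-c}\|x\|_H+C\big)$.
\item[(iii)] If $x_j$ is bounded and $\zeta^j$ converges, then $M(x_j,\zeta^j)$ has
a convergent subsequence.
\item[(iv)] The sets $M(x,\cH_0)$ and $D_\zeta M(x,\zeta)\cH_0$ are dense in $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $\mathcal W=L^2(0,1;V)\cap H^1(0,1;V^*)$ embeds in
$C([0,1];H)\cap L^4(0,1;E)$. By \eqref{B} and Young's inequality,
\[
\tfrac d{dt}\|y\|_H^2+c\|y\|_V^2\le C\|Z\|_E^4\|y\|_H^2+C(1+\|Z\|_E^4).
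\]
The Galerkin method gives a solution in $\mathcal W$, and (ii) follows. We also have
\[
\langle D\cN(u)v,v\rangle\le\tfrac34\|v\|_V^2+C\|u\|_E^4\|v\|_H^2 .
\]
This gives uniqueness. It also shows that the continuous polynomial map
$(y,x,Z)\mapsto(y'+Ay-\cN(y+Z),\,y(0)-x)$, with values in $L^2(0,1;V^*)\times H$,
has an invertible derivative in $y\in\mathcal W$. The analytic implicit function
theorem gives (i).

In (iii), the solutions $y_j$ are bounded in $\mathcal W$. By the Aubin--Lions
lemma, a subsequence converges in $H$ at some time $t_0<1$. Continuous dependence
on $[t_0,1]$ gives convergence at time $1$.

For (iv), any $x\in H$ is joined to any point of $V$ by a path in $\mathcal W$.
This path solves the equation, or its linearisation, with some source in
$L^2(0,1;V^*)$. The endpoint depends continuously on the source, and $Q^{1/2}\cH_0$
is dense in $L^2(0,1;V^*)$.
\end{proof}

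\subsection{Exponential estimates}
We use standard facts on Gaussian measures from \cite[Chapters 2 and 4]{Bog}. Put
\[
T=2\lceil\epsilon^{-2}\rceil,\qquad L=\lceil\epsilon^{-3}\rceil,\qquad
J(x)=\log(1+\|x\|_H).
\]
Let $\Omega_\epsilon(r)$ be the set of input sequences which can be written as
\[
w_n=h_n+w_n'\quad(|n|\le2L),\qquad \|h\|\le r,\quad |w'_n|\le\epsilon^{1/3}.
\]

\begin{lemma}\label{l:borell}
$\PP(w^\epsilon\notin\Omega_\epsilon(r))\le e^{-r^2/2\epsilon}$.
\end{lemma}

\begin{proof}
By Fernique's theorem, $\max_{|n|\le2L}|w_n^\epsilon|\le\epsilon^{1/3}$ with
probability at least $1/2$. Borell's inequality says that the enlargement of a set
of measure at least $1/2$ by the Cameron--Martin ball of radius $t$ has measure at
least $1-e^{-t^2/2}$. Take $t=r/\sqrt\epsilon$.
\end{proof}

\begin{lemma}\label{l:tail}
Every invariant probability measure $\nu_\epsilon$ satisfies
$\nu_\epsilon(J>t)\le Ce^{-c\sqrt t/\epsilon}$ for $t\ge C$. Moreover
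$\sup_n\EE_xJ(u(n))\le J(x)+C$, and there is $R$ such that
$\EE_xJ(u(1))\le J(x)-c$ for $\|x\|_H>R$.
\end{lemma}

\begin{proof}
Let $\Sigma_k=C\sum_{i=1}^k|w^\epsilon_{-i}|^4$ and $Y=\sup_{k\ge0}(\Sigma_k-ck/2)$.
Iterating Proposition \ref{p:M}(ii) gives
\[
\|u_0\|_H\le e^{Y}\big(e^{-cn/2}\|u_{-n}\|_H+C\big).
\]
The seminorm $\Sigma_k^{1/4}$ has mean at most $C\sqrt\epsilon\,k^{1/4}$. Its
Lipschitz constant in the Cameron--Martin directions is at most $C\sqrt\epsilon$.
By Gaussian concentration, for $t\ge1$,
\[
\PP(Y>t)\le\sum_ke^{-c\sqrt{t+k}/\epsilon}\le Ce^{-c\sqrt t/\epsilon}.
\]
This proves the second claim, and the first follows by letting $n\to\infty$ for a
stationary orbit. The third follows by taking logarithms in Proposition
\ref{p:M}(ii).
\end{proof}

Invariant measures exist by the usual Krylov--Bogoliubov argument. Our results hold
for any choice of $\nu_\epsilon$.

\section{Laplace asymptotics on the path space}\label{sec:lap}

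Let $\cX$ be the space of input sequences with
\[
\|w\|_\cX^4=\sum_{n\in\mathbb Z}(1+|n|)^{-2}|w_n|^4<\infty .
\]
The law of $(\zeta_n)$ is a Gaussian measure on $\cX$ with Cameron--Martin space
$\cH$, and $\cX^*\subset\cH\subset\cX$. Write $C_b^\infty$ for the functions whose
derivatives of every order are bounded. Since $\|\cdot\|_\cX^4$ and $|\cdot|^4$ are
continuous polynomials, $\cX$ and $\cE$ have $C_b^\infty$ bump functions.

Let $\cO\subset\cX$ be open and $G\in C_b^\infty(\cO)$. Suppose that:
\begin{enumerate}
\item[(G1)] $\rho=\min\{\|h\|:h\in\cH\cap\cO,\ G(h)\ge0\}$ exists and is positive.
We denote the set of minimisers by $\cK$.
\item[(G2)] At each $h\in\cK$ we have $DG(h)\ne0$, and $G|_\cH$ is real-analytic
near $h$ in $\cH$.
\end{enumerate}
For $h\in\cK$ we then have $G(h)=0$ and $h=\lambda DG(h)$ with $\lambda>0$. Let
$\cS_h$ be the operator on $h^\perp\subset\cH$ with quadratic form $\lambda D^2G(h)$.
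It is of trace class, because this form is bounded on $\cX$
\cite[Theorem I.4.6]{Kuo}. It depends only on the hypersurface $\{G=0\}\cap\cH$.
Indeed, if $h'$ lies on this hypersurface near $h$ and $k$ is its component in
$h^\perp$, then
\begin{equation}\label{S}
\|h'\|^2=\rho^2+\langle(\Id-\cS_h)k,k\rangle+o(\|k\|^2).
\end{equation}
Let ${\det}'(\Id-\cS_h)$ be the product of the nonzero eigenvalues of $\Id-\cS_h$.

\begin{theorem}\label{thm:lap}
Let $\cC\subset\cO$ be closed in $\cX$. Let $\chi\in C_b^\infty(\cX)$ be nonnegative,
supported in $\cC$, and not identically zero on $\cK$. Put $I=\rho^2/2$ and
$p_\epsilon=\EE[\chi(w^\epsilon)\one\{G(w^\epsilon)\ge0\}]$.
\begin{enumerate}
\item[(a)] There are $b\in\mathbb N$, a rational $\kappa\ge0$ and polynomials $P_j$,
with $P_0\neq0$, such that for every $N$
\begin{equation}\label{exp}
p_\epsilon=\epsilon^{1/2-\kappa}e^{-I/\epsilon}
\Big(\sum_{j=0}^N\epsilon^{j/b}P_j(|\log\epsilon|)+o(\epsilon^{N/b})\Big).
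\end{equation}
\item[(b)] Suppose that $\cK$ is a $C^1$ submanifold of $\cH$ of dimension $d$, and
that $T_h\cK=\ker(\Id-\cS_h)$ for all $h\in\cK$. Then
\[
p_\epsilon\sim\frac{(2\pi\epsilon)^{(1-d)/2}}{2\pi\rho}\,e^{-I/\epsilon}
\int_\cK\chi(h)\,{\det}'(\Id-\cS_h)^{-1/2}\,d\mathrm{vol}(h).
\]
If $d=0$, then $\kappa=0$, $b=1$ and the $P_j$ are constants.
\item[(c)] There is $\eta>0$ such that, for $0<t\le\eta$,
\[
\PP(w^\epsilon\in\cC,\ |G(w^\epsilon)|\le t)\le Ct\epsilon^{-1/2}+e^{-(I+\eta)/\epsilon}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: charts.} Fix $h\in\cK$ and put $\mathsf e=h/\rho$. As a multiple of
$DG(h)$, it belongs to $\cX^*$. Write $w=\sigma\mathsf e+v$ with
$v\in\cX_1=\ker\mathsf e$. For $w=w^\epsilon$, the variable $\sigma$ is
$N(0,\epsilon)$ and independent of $v$. By the implicit function theorem, $h$ has a
neighbourhood $\{|\sigma-\rho|<r_0,\ \|v\|_\cX<r_1\}$ on which $\partial_\sigma G\ge c$
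and
\[
G\ge0\iff\sigma\ge\psi(v).
\]
The function $\psi$ has bounded derivatives, and $\psi|_{h^\perp}$ is analytic near
$0$. It satisfies $\psi(0)=\rho$, $D\psi(0)=0$ and $\rho D^2\psi(0)=-\cS_h$. We call
this neighbourhood a chart. We may decrease $r_1$ later.

The set $\cK\cap\cC$ is compact in $\cX$. Cover it by finitely many charts, with a
subordinate $C_b^\infty$ partition of unity near it. Balls of $\cH$ are compact in
$\cX$. So, for small $\eta$, all points of $\cC\cap\{G\ge-\eta\}$ outside a fixed
neighbourhood of $\cK\cap\cC$ have action at least $I+2\eta$. By Schilder's theorem
this set has probability at most $e^{-(I+\eta)/\epsilon}$. Integrating in $\sigma$
in each chart now proves (c). For (a) and (b) it remains to expand $p_\epsilon$ when
$\chi$ is supported in one chart.

\emph{Step 2: the normal direction.} Choose $\Theta\in C_b^\infty(\cX_1)$ equal to
$\psi^2/2$ near $0$, and decrease $r_1$ accordingly. Repeated integration by parts
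gives
\[
\int_{\psi(v)}^\infty\chi(\sigma\mathsf e+v)e^{-\sigma^2/2\epsilon}
\frac{d\sigma}{\sqrt{2\pi\epsilon}}
=\sqrt{\frac\epsilon{2\pi}}\,e^{-\Theta(v)/\epsilon}
\Big(\sum_{j<N}\epsilon^jf_j(v)+O(\epsilon^N)\Big).
\]
Here $f_j\in C_b^\infty(\cX_1)$ and $f_0(v)=\chi(\psi(v)\mathsf e+v)/\psi(v)$. All
terms vanish for $\|v\|_\cX\ge r_1$. Thus we need to expand
$\EE[\varphi(v)e^{-\Theta(v)/\epsilon}]$ for $\varphi\in C_b^\infty(\cX_1)$ supported
near $0$.

\emph{Step 3: reduction to finite dimension.} Let $K=1+\sup\|D^2\Theta\|$. Take an
orthonormal basis of $h^\perp$ consisting of elements of $\cX^*$. We begin it with a
basis of $\ker(\Id-\cS_h)$, which lies in $\cX^*$ because $k=\cS_hk$ on this kernel.
Let $\Pi$ be the projection on the first $n$ basis vectors, and let
$\cH'=h^\perp\cap\ker\Pi$. Since $\cH$ embeds compactly in $\cX$, we can choose $n$
so large that
\[
2K\|k\|_\cX^2\le\|k\|^2\qquad(k\in\cH').
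\]
Write $v=x+\sqrt\epsilon\,v'$, where $x=\Pi v\in\mathbb R^n$ and $v'$ is the
independent standard Gaussian element with Cameron--Martin space $\cH'$. By Gaussian
concentration, $\EE e^{a\|v'\|_\cX^2}<\infty$ for all $a<K$.

The map $k\mapsto-(\Id-\Pi)D\Theta(x+k)$ is a contraction of $\cH'$. Its fixed point
$k(x)$ is smooth in $x$, analytic near $0$, and $k(0)=0$. It is the unique minimiser
of $\frac12\|k\|^2+\Theta(x+k)$ on $\cH'$. Put $\bar x=x+k(x)$ and
\[
g(x)=\tfrac12\|\bar x\|^2+\Theta(\bar x)-I .
\]
Near $0$ we have $g(x)=\frac12\|\psi(\bar x)\mathsf e+\bar x\|^2-I$. So $g$ is
analytic and nonnegative there, and its zeros correspond to the points of $\cK$. We
take $r_1$ so small that only such $x$ occur.

Shift $\sqrt\epsilon\,v'$ by $k(x)$. The linear term in the Cameron--Martin density
cancels the linear term in the Taylor expansion of $\Theta$ at $\bar x$. This gives
the exact formula
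\begin{equation}\label{red}
\EE[\varphi(v)e^{-\Theta(v)/\epsilon}]
=\frac{e^{-I/\epsilon}}{(2\pi\epsilon)^{n/2}}
\int_{\mathbb R^n}e^{-g(x)/\epsilon}\,a(x,\sqrt\epsilon)\,dx,
\end{equation}
where
\[
a(x,\tau)=\EE\Big[\varphi(\bar x+\tau v')
\exp\Big(-\int_0^1(1-t)D^2\Theta(\bar x+t\tau v')[v',v']\,dt\Big)\Big].
\]
Every derivative of the integrand in $(x,\tau)$ is bounded by a polynomial in
$\|v'\|_\cX$ times $e^{K\|v'\|_\cX^2/2}$. Hence $a$ is smooth. It is compactly
supported in $x$, and it is even in $\tau$ by the symmetry $v'\mapsto-v'$. So
$a(x,\sqrt\epsilon)$ has an expansion in powers of $\epsilon$ with smooth
coefficients.

\emph{Step 4: conclusion.} We use the following consequence of resolution of
singularities \cite[Chapter 7]{AGV}. If $g\ge0$ is real-analytic near the support of
$a\in C_c^\infty(\mathbb R^n)$, then $\int e^{-g/\epsilon}a\,dx$ has an asymptotic
expansion in the terms $\epsilon^{j/b}|\log\epsilon|^l$, with $j\ge0$, $0\le l<n$,
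and $b$ depending only on $g$ and on a compact set containing the support. Together
with Steps 1--3, this shows that $e^{I/\epsilon}p_\epsilon$ has an expansion in such
terms, with $j$ ranging over a set of integers bounded below.

To see that the expansion is not trivial, centre a chart at a point where $\chi>0$.
The integral in Step 2 is then at least
$c\sqrt\epsilon\,\varphi(v)e^{-\Theta(v)/\epsilon}$ for a bump function
$\varphi\ge0$ with $\varphi(0)=1$. In \eqref{red} we have $a\ge0$, $a(0,0)>0$ and
$g(x)\le C|x|^2$. Hence $p_\epsilon\ge c\sqrt\epsilon\,e^{-I/\epsilon}$. This proves
(a).

In case (b), $D^2g(0)$ is the Schur complement of the $\cH'$ block of $\Id-\cS_h$,
and it has the same kernel. Thus $g$ is a Morse--Bott function near $0$. The
classical Laplace method gives
\[
p_\epsilon\sim\sqrt{\epsilon/2\pi}\,(2\pi\epsilon)^{-d/2}e^{-I/\epsilon}
\int_\cK\chi\,\omega\,d\mathrm{vol}
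\]
with a continuous density $\omega$, and an expansion in integer powers if $d=0$.
Being determined by these asymptotics, $\omega$ does not depend on the chart. We
compute it at the centre, where $\Pi$ is an isometry on $T_h\cK$. Diagonalising the
$\cH'$ block $\cS'$ of $\cS_h$ gives
$\EE e^{-D^2\Theta(0)[v',v']/2}=\det(\Id-\cS')^{-1/2}$. Therefore
\[
\omega(h)=\rho^{-1}\big[{\det}'D^2g(0)\,\det(\Id-\cS')\big]^{-1/2}
=\rho^{-1}{\det}'(\Id-\cS_h)^{-1/2}. \qedhere
\]
\end{proof}

\section{The skeleton equation near equilibria}\label{sec:loc}

Put $S=M(\cdot,0)$. An equilibrium $a$ of \eqref{skel} with $h=0$ is \emph{stable}
if the spectrum of $DS(a)$ lies in the open unit disc. An equilibrium $s$ is a
\emph{saddle} if $DS(s)$ has a simple eigenvalue $\Lambda>1$ and the rest of its
spectrum lies in that disc. Near a saddle we write $x=s+(\xi,x')$, where
$\xi\in\mathbb R$ is the unstable coordinate. Balls near equilibria are taken in
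equivalent norms in which the stable part of the derivative is a strict contraction.

\begin{lemma}\label{l:loc}
There is $\gamma<1$ with the following properties.
\begin{enumerate}
\item[(i)] Let $\BB$ be a sufficiently small closed ball centred at a stable
equilibrium, and let $\delta$ be sufficiently small. For $|\zeta|\le3\delta$, the
map $M(\cdot,\zeta)$ is a $\gamma$-contraction of $\BB$ into a smaller concentric
ball. Hence inputs $(w_n)_{n<0}$ bounded by $3\delta$ have a unique orbit in $\BB$.
We denote its value at time $0$ by $\Psi(w)$.
\item[(ii)] Let $\DD=\{|\xi|\le\varrho_0,\ \|x'\|\le\varrho_0\}$ be a sufficiently
small box at a saddle, and let $\delta$ be sufficiently small. Given $x'$ and inputs
$(w_n)_{n\ge0}$ bounded by $3\delta$, there is a unique orbit in $\DD$ whose stable
coordinate at time $0$ is $x'$. We denote its unstable coordinate at time $0$ by
$\Gamma(x',w)$. It stays within $C(\|x'\|+\sup|w_n|)$ of $s$. For any other orbit
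with the same $x'$ and the same inputs, the difference of the unstable coordinates
keeps its sign and grows by a factor at least $\gamma^{-1}$ at each step inside
$\DD$.
\item[(iii)] The maps $\Psi$ and $\Gamma$ extend holomorphically to the
corresponding complex balls, with the supremum norm on inputs. Changing the inputs
with $|n|\ge N$ changes them by at most $C\gamma^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near an equilibrium, $M$ has a holomorphic extension. It differs from its linear
part in $x$ by a remainder whose Lipschitz constant in $x$ is as small as we wish,
and whose value at the equilibrium is $O(|\zeta|)$. This gives (i), and (iii) for
$\Psi$.

For (ii) we use Perron's method. Solve the stable component of the recursion for
$x'_{n+1}$ and the unstable component for $\xi_n$. This defines a map of sequences
in $\DD$. It is a contraction for the supremum norm, and also for the norm
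$\sup_n\gamma^n\|x_n\|$ if $\gamma$ is close to $1$. The first norm gives existence,
uniqueness, the bound and holomorphy. The second gives (iii). Finally, differences
of orbits in $\DD$ preserve the cone $\{\|x'\|\le|\xi|\}$. In this cone the unstable
difference is multiplied by a number close to $\Lambda$.
\end{proof}

We call an input $\zeta$ \emph{quiet} if $|\zeta|\le\delta$. Choose
$\mathsf c\in C_b^\infty(\cE;\cE)$ with $|\mathsf c|\le2\delta$ and
$\mathsf c(\zeta)=\zeta$ for quiet $\zeta$. Define $\widetilde\Psi(w)$ and
$\widetilde\Gamma(x',w)$ by replacing each input $w_n$ with $\mathsf c(w_n)$.

\begin{lemma}\label{l:smooth}
$\widetilde\Psi$ is of class $C_b^\infty$ on $\cX$, and $\widetilde\Gamma$ is of
class $C_b^\infty$ on $\{\|x'\|<\varrho_0/2\}\times\cX$.
\end{lemma}

\begin{proof}
Let $\Psi_N$ be obtained from $\Psi$ by setting the inputs with $|n|>N$ to zero. The
difference $\Psi_{N+1}-\Psi_N$ is holomorphic and $O(\gamma^N)$ on the ball of radius
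$3\delta$. By Cauchy's estimates, its $k$-th derivative for the supremum norm is
$O_k(\gamma^N)$ on the ball of radius $2\delta$. This bound survives composition
with $\mathsf c$. The difference depends only on inputs with $|n|\le N+1$, and these
are bounded by $(N+2)^{1/2}\|w\|_\cX$. Its $k$-th derivative on $\cX$ is therefore
$O_k(N^{k/2}\gamma^N)$, which is summable in $N$. The proof for $\widetilde\Gamma$ is
the same.
\end{proof}

A set or a function is called \emph{cylindrical} if it depends on finitely many
inputs.

\begin{lemma}\label{l:nbhd}
Let $\cK_0$ be a compact subset of the sphere $\{\|h\|=\rho\}$ of $\cH$. Suppose that
$|h_n|\le\delta/8$ for all $h\in\cK_0$ and $|n|\ge n_0$. Then there are an open
cylindrical neighbourhood $\cO$ of $\cK_0$ and $\eta_0>0$ with the following
property. If $w=h+w'\in\cO$, $\|h\|\le\rho+\eta_0$ and $\sup|w_n'|\le\eta_0$, then
\[
|w_n|\le\delta/4\qquad\text{for all }|n|\ge n_0 .
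\]
\end{lemma}

\begin{proof}
Otherwise we find counterexamples $h^j$ which converge coordinatewise to some
$h\in\cK_0$, with $\limsup\|h^j\|\le\rho=\|h\|$. Then $h^j\to h$ weakly, hence
strongly in $\cH$, and so uniformly in $n$. This is a contradiction.
\end{proof}

\section{Sharp asymptotics for the invariant measures}\label{sec:inv}

\begin{condition}\label{a:mono}
A stable equilibrium $a$ attracts every solution of \eqref{skel} with $h=0$.
\end{condition}

If $f=0$ and $\mathsf L=0$, this holds with $a=0$ by the energy inequality. Thus it
holds for \eqref{sbe} and for the unforced Navier--Stokes equation.

By Lemma \ref{l:loc}(i), each $h\in\cH$ has a unique solution $u^h$ of \eqref{skel}
which tends to $a$ at $-\infty$. Put $\Phi(h)=u^h(0)$. The quasi-potential is
\[
U(\phi)=\inf\{\tfrac12\|h\|^2:\Phi(h)=\phi\}.
\]
For \eqref{sbe} with $Q=A^\alpha$, this is the rate function $U^\alpha$ of
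\cite[Section 4.3]{BFZ1}. Given $F$ and $z$, an \emph{instanton} is a minimiser of
$\|h\|$ subject to $F(\Phi(h))\ge z$. We define $\cS_h$ by \eqref{S} for the
hypersurface $\{F\circ\Phi=z\}$.

\begin{theorem}\label{thm:inv}
Suppose Assumption \ref{a:mono} holds. Let $F:H\to\mathbb R$ be real-analytic, and
let $z>F(a)$ be a value of $F$ such that $DF\ne0$ on $\{F=z\}$. Then
$I=\inf_{F\ge z}U$ lies in $(0,\infty)$, and $\nu_\epsilon(F\ge z)$ has an expansion
of the form \eqref{exp}.

If $\Id-\cS_h$ is invertible at every instanton, then there are finitely many
instantons, and for every $N$
\[
\nu_\epsilon(F\ge z)=\sqrt{\frac{\epsilon}{4\pi I}}\;e^{-I/\epsilon}
\Big(\sum_h\det(\Id-\cS_h)^{-1/2}+c_1\epsilon+\dots+c_N\epsilon^N
+O(\epsilon^{N+1})\Big).
\]
\end{theorem}

We first show that long orbits forget their initial values.

\begin{lemma}\label{l:forget}
Let $u^j$ be orbits on $[-N_j,0]$, with $N_j\to\infty$ and $J(u^j_{-N_j})=o(N_j)$.
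Suppose that their inputs are $h^j+w'^j$, where $h^j\to h$ weakly in $\cH$ and
$\sup_n|w_n'^j|\to0$. Then $u_0^j\to\Phi(h)$.
\end{lemma}

\begin{proof}
The inputs are uniformly bounded, and only a bounded number of them exceed any fixed
size. By Proposition \ref{p:M}(ii), $u^j$ is uniformly bounded on $[-N_j/2,0]$. Each
input converges to $h_n$ in $\cE$. By Proposition \ref{p:M}(iii), a subsequence of
$u^j$ converges pointwise to a bounded orbit $(u_n)_{n\le0}$ with inputs $h$. Since
$h_n\to0$, this orbit is relatively compact, and its limit set at $-\infty$ is
compact and $S$-invariant. The stable point $a$ attracts compact sets uniformly, so
that limit set is $\{a\}$. Hence $u=u^h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
The set $\{F>z\}$ is open and nonempty, so $I<\infty$ by Proposition \ref{p:M}(iv).
Lemma \ref{l:forget} shows that $\Phi$ is weakly sequentially continuous. Hence the
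set $\cK$ of instantons is nonempty, and it is a compact subset of the sphere of
radius $\rho=\sqrt{2I}>0$.

Fix $\BB$ and $\delta$ at $a$. Apply Lemma \ref{l:nbhd} with $\cK_0=\cK$ and $n_0$
large. Let $\tilde u(w)$ be the orbit with inputs $w$ which starts at time $-n_0$
from $\widetilde\Psi(\theta_{-n_0}w)$, and put
\[
G(w)=F(\tilde u_0(w))-z .
\]
By Lemma \ref{l:loc}(iii), after shrinking $\cO$, the initial point and the $n_0$
inputs involved stay close to a compact set. Near that set, $M$ and $F$ have bounded
holomorphic extensions. So $G\in C_b^\infty(\cO)$ by Lemma \ref{l:smooth}.

If $h\in\cH\cap\cO$ and $\|h\|\le\rho$, the cut-off is inactive near $h$ in $\cH$.
There $G=F\circ\Phi-z$, and this function is analytic. At an instanton, its
derivative with respect to $h_{-1}$ is nonzero by Proposition \ref{p:M}(iv). Thus
(G1) and (G2) hold. Choose a cylindrical $\chi\in C_b^\infty$ with $0\le\chi\le1$,
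supported in $\cO$ and equal to $1$ on a cylindrical neighbourhood of $\cK$.

We claim that the following holds for some $\eta\in(0,\eta_0)$ and all small
$\epsilon$. If $u$ is an orbit with inputs $w\in\Omega_\epsilon(\rho+\eta)$ and
$J(u_{-T})\le1/\epsilon$, then
\begin{align}
F(u_0)\ge z\ &\Longrightarrow\ \chi(w)=1,\label{c1}\\
\chi(w)\ne0\ &\Longrightarrow\ |F(u_0)-z-G(w)|\le\gamma^{T/4}.\label{c2}
\end{align}
If \eqref{c1} failed along $\eta_j,\epsilon_j\to0$, the controls would have a weak
limit point $h$ with $\|h\|\le\rho$. By Lemma \ref{l:forget}, $h\in\cK$. The inputs
would then converge coordinatewise to $h$, which is a contradiction.

For \eqref{c2}, Lemma \ref{l:nbhd} shows that all inputs in $[-T,-n_0)$ are quiet.
Apply Lemma \ref{l:forget} on $[-T,-T/2]$. Every limit point of $u_{-T/2}$ is the
endpoint of an orbit issued from $a$ with quiet inputs, so it lies in the interior
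of $\BB$. Hence $u_{-T/2}\in\BB$ for small $\epsilon$. By contraction,
$\|u_{-n_0}-\tilde u_{-n_0}(w)\|_H\le C\gamma^{T/2}$. The remaining $n_0$ steps and
$F$ are Lipschitz near the compact set above. This proves \eqref{c2}.

Now let $u$ be a stationary solution. By \eqref{c1} and \eqref{c2},
\[
\one\{F(u_0)\ge z\}=\chi(w^\epsilon)\one\{G(w^\epsilon)\ge0\}
\]
outside the three events
\[
w^\epsilon\notin\Omega_\epsilon(\rho+\eta),\qquad J(u_{-T})>1/\epsilon,\qquad
\{\chi(w^\epsilon)\ne0,\ |G(w^\epsilon)|\le\gamma^{T/4}\}.
\]
By Lemmas \ref{l:borell} and \ref{l:tail} and Theorem \ref{thm:lap}(c), their total
probability is at most $e^{-(I+c)/\epsilon}$. Theorem \ref{thm:lap}(a) gives the
expansion. If every $\Id-\cS_h$ is invertible, then \eqref{S} shows that the
instantons are isolated. We then apply Theorem \ref{thm:lap}(b) with $d=0$.
\end{proof}

\begin{remark}
Let $u=u^h$, and let $p$ solve $-p'+Ap=D\cN(u)^*p$ with $p(0)=\lambda DF(u(0))$.
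Differentiating \eqref{skel} twice gives $h=Q^{1/2}p$ on $(-\infty,0]$ and
\[
\langle\cS_hk,k\rangle=\lambda D^2F(u(0))[v(0),v(0)]
+2\int_{-\infty}^0\langle B(v,v),p\rangle\,dt ,
\]
where $v'+Av=D\cN(u)v+Q^{1/2}k$ and $v(-\infty)=0$. This is the stationary version of
the operator used numerically in \cite{STGS}. If $F$ is linear and $z$ is close to
$F(a)$, the instanton is unique and nondegenerate. Indeed, the instantons tend to
$0$ as $z\downarrow F(a)$. The Lagrange system has a unique small solution by the
implicit function theorem, and $\lambda\to0$.
\end{remark}

\section{The Eyring--Kramers law}\label{sec:EK}

\begin{condition}\label{a:bi}
Equation \eqref{skel} with $h=0$ has two stable equilibria $a_\pm$ and a saddle $s$.
Every solution converges to one of them. One branch of the unstable manifold of $s$
is attracted to $a_-$ and the other to $a_+$.
\end{condition}

Fix small balls $\BB_\pm$ at $a_\pm$ and a box $\DD$ at $s$, pairwise disjoint, as in
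Lemma \ref{l:loc}. Let $\tau$ be the first integer time at which the solution of
\eqref{spde} is in $\BB_+$. Now let $u^h$ be the solution of \eqref{skel} which tends
to $a_-$ at $-\infty$, and put
\[
I_-=\inf\{\tfrac12\|h\|^2:\ u^h(t)\not\to a_-\text{ as }t\to+\infty\}.
\]
We call the minimisers \emph{instantons}. We shall see that their solutions tend to
$s$, and that $\{h':u^{h'}\to s\}$ is an analytic hypersurface near each of them. It
defines $\cS_h$ through \eqref{S}. An instanton is \emph{nondegenerate} if
$\dot h\in\cH$ and $\ker(\Id-\cS_h)=\mathbb R\dot h$. We define $I_+$ by exchanging
the two wells.

\begin{theorem}\label{thm:EK}
Suppose Assumption \ref{a:bi} holds. Then $0<I_\pm<\infty$, and there are $C_\pm>0$,
$\kappa_\pm\in\mathbb Q$ and $m_\pm\in\mathbb N_0$ such that the rates
\[
r^\pm_\epsilon=C_\pm\,\epsilon^{-\kappa_\pm}|\log\epsilon|^{m_\pm}e^{-I_\pm/\epsilon}
\]
have the following properties as $\epsilon\to0$.
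\begin{enumerate}
\item[(i)] Uniformly in $x\in\BB_-$, we have $r^-_\epsilon\,\EE_x\tau\to1$ and
$\PP_x(r^-_\epsilon\tau>t)\to e^{-t}$ for each $t>0$. The same holds with the wells
exchanged.
\item[(ii)] $\nu_\epsilon(\BB_-\cup\BB_+)\to1$ and
$\nu_\epsilon(\BB_-)/\nu_\epsilon(\BB_+)\sim r^+_\epsilon/r^-_\epsilon$.
\item[(iii)] Suppose that, up to time shifts, there are finitely many instantons
from $a_-$, all nondegenerate. Then $\kappa_-=m_-=0$, and summing over them,
\[
C_-=\sum_h\frac{\|\dot h\|}{2\pi\|h\|}\,{\det}'(\Id-\cS_h)^{-1/2}.
\]
\end{enumerate}
\end{theorem}

We write $I=I_-$ and $\rho=\sqrt{2I}$. We orient $\xi$ so that the branch $\xi>0$
leads to $a_+$.

\subsection{The instantons}

\begin{lemma}\label{l:exit}
There are $\varrho_1,\delta,N_1>0$ with the following property. Let an orbit with
quiet inputs $w$ start at $x=s+(\xi,x')$, where $\|x-s\|\le\varrho_1$ and
$g=\xi-\Gamma(x',w)\ne0$. Then it lies in $\BB_{\operatorname{sign}g}$ from time
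$N_1+\log|g|/\log\gamma$ on. Moreover, every bounded orbit whose inputs tend to $0$
converges to $a_-$, $s$ or $a_+$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:loc}(ii), the orbit leaves $\DD$ by time $C+\log|g|/\log\gamma$.
Consider a sequence of such orbits with $\varrho_1,\delta\to0$. Their exit times tend
to infinity. By Proposition \ref{p:M}(iii), the last points before the exit converge
along a subsequence. The limit has a backward $S$-orbit in $\DD$, and its image is
not in the interior of $\DD$. So it lies on the local unstable manifold and differs
from $s$. The orbit defining $\Gamma$ tends to $s$ uniformly, so the limit lies on
the branch with the sign of $g$. Its $S$-orbit enters the interior of
$\BB_{\operatorname{sign}g}$ after finitely many steps. The first claim follows by
contradiction.

Now take a bounded orbit with inputs tending to $0$. It is relatively compact. If one
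of its limit points is attracted to $a_\pm$, the orbit is eventually trapped in
$\BB_\pm$ and converges to $a_\pm$. Otherwise $s$ is a limit point. By the first
claim the orbit eventually stays in $\DD$. By the bound in Lemma \ref{l:loc}(ii), its
limit set has stable coordinate controlled by an orbit of $S$ that remains in $\DD$
for all positive and negative times. The only such orbit is $s$, so the orbit
converges to $s$.
\end{proof}

From now on $\delta$ is fixed. Let $\cK$ be the set of instantons, and let
$\cK_0=\{h\in\cK:|h_0|\ge\delta\}$.

\begin{lemma}\label{l:inst}
We have $0<I<\infty$. The set $\cK_0$ is nonempty and compact, and
$\cK=\bigcup_{n\in\mathbb Z}\theta_n\cK_0$. The orbit of an instanton avoids $\BB_+$
and tends to $s$.

Moreover, for each $\varrho>0$ there are $\eta>0$ and $l\in\mathbb N$ with the
following property. Let an orbit start in $\BB_-$, with inputs $w=h+w'$ such that
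$\|h\|\le\rho+\eta$, $\sup|w'_n|\le\eta$ and the first $l$ inputs are quiet. Suppose
that at time $m$ it is in $\BB_+$, or has spent $l$ consecutive steps outside
$\BB_-$. Then it has a non-quiet input at a time $n\le m$ with
$\operatorname{dist}_\cH(\theta_nh,\cK_0)<\varrho$.
\end{lemma}

\begin{proof}
Proposition \ref{p:M}(iv) gives $I<\infty$. An orbit $u^h$ with quiet inputs stays in
$\BB_-$. Hence $I>0$, and every instanton has an integer shift in $\cK_0$. If $u^h$
visits $\BB_+$, we can switch off the control at that time and then multiply it by a
number slightly less than $1$. The new orbit still tends to $a_+$. So
\begin{equation}\label{avoid}
\|h\|\le\rho\ \Longrightarrow\ u^h\text{ avoids }\BB_+ .
\end{equation}
With Lemma \ref{l:exit}, this shows that the orbits of instantons tend to $s$.

Take a sequence of orbits $u^j$ as in the last assertion, with $\eta_j\to0$ and
$l_j\to\infty$. The number of non-quiet inputs is bounded. Along a subsequence their
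times form finitely many clusters, of bounded length and at diverging distances from
each other and from the starting time. Let $n_j$ be the first time of the first
cluster. We may assume that $\theta_{n_j}h^j\to h$ weakly, with $\|h\|\le\rho$. Since
$u^j$ stays in $\BB_-$ before $n_j$, contraction gives $u^j_{n_j+n}\to u^h_n$ for
each $n$.

Suppose that $u^h$ tends to $a_-$. By \eqref{avoid}, $u^j$ is back in $\BB_-$ a
bounded time after the cluster, without having visited $\BB_+$. It stays there until
the next cluster, to which we apply the same argument. Because of the hypothesis at
time $m$, some cluster starting no later than $m$ has a limit $u^h$ which does not
tend to $a_-$. For this cluster $\|h\|\ge\rho$. Hence $\theta_{n_j}h^j\to h$
strongly, and $h\in\cK_0$.

Applied to a minimising sequence with $w'=0$, this shows that $\cK_0\ne\emptyset$.
Applied to a sequence in $\cK_0$, it gives compactness, since $|h_0^j|\ge\delta$
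forces $n_j$ to be bounded. It also proves the last assertion by contradiction.
\end{proof}

\subsection{The transition rate}
By Lemma \ref{l:exit}, the orbit of an instanton cannot leave $\DD$ once it is close
to $s$ and its inputs are quiet. By Lemma \ref{l:loc}(ii) it then stays close to $s$.
Since $\cK_0$ is compact, we can choose $n_0$ such that, for all $h\in\cK_0$,
\[
\|u^h_{n_0}-s\|\le\varrho_1/4,\qquad |h_n|\le\delta/8\quad(|n|\ge n_0).
\]
Take $\cO$ and $\eta_0$ from Lemma \ref{l:nbhd}. Let $\tilde u(w)$ start at time
$-n_0$ from $\widetilde\Psi(\theta_{-n_0}w)$, where $\widetilde\Psi$ belongs to
$a_-$. We shrink $\cO$ so that for $w\in\cO$ we have $|w_0|>\delta/2$, the orbit
$\tilde u(w)$ keeps a fixed distance from $\BB_+$ up to time $n_0$, and
$\|\tilde u_{n_0}(w)-s\|\le\varrho_1/2$. Writing $\tilde u_{n_0}(w)=s+(\xi,x')$,
define
\[
G(w)=\xi-\widetilde\Gamma(x',\theta_{n_0}w).
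\]
As in Section \ref{sec:inv}, we may assume that $G\in C_b^\infty(\cO)$.

If $h\in\cH\cap\cO$ and $\|h\|\le\rho$, the cut-offs are inactive near $h$ in $\cH$.
There $G$ is analytic. By Lemma \ref{l:exit}, the solution tends to $a_-$, $s$ or
$a_+$ according as $G$ is negative, zero or positive. The derivative of $G$ with
respect to $h_{n_0-1}$ is nonzero by Proposition \ref{p:M}(iv). Thus (G1) and (G2)
hold, and the set of minimisers is $\cK\cap\cO$.

Choose a cylindrical $\chi_0\in C_b^\infty$ with $0\le\chi_0\le1$, with support
$\cC\subset\cO$, and equal to $1$ on a cylindrical neighbourhood of $\cK_0$. To count
each transition once, put
\[
\chi(w)=\chi_0(w)\prod_{k=1}^{2n_0}\big(1-\chi_0(\theta_{-k}w)\big).
\]
Suppose that the numbers $\chi_0(\theta_nw)$ vanish outside an interval of length
$2n_0$, and that one of them equals $1$. Then the sum telescopes:
\begin{equation}\label{tel}
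\sum_n\chi(\theta_nw)=1-\prod_n\big(1-\chi_0(\theta_nw)\big)=1 .
\end{equation}
In particular \eqref{tel} holds for $w\in\cK$. Define
\[
r=\EE\big[\chi(w^\epsilon)\one\{G(w^\epsilon)\ge0\}\big].
\]
By Theorem \ref{thm:lap}(a), $r$ is equivalent to a rate $r_\epsilon^-$ of the form
stated in Theorem \ref{thm:EK}.

In case (iii), $\cK$ is a finite union of $C^1$ curves $t\mapsto\theta_th$. The
hypersurface $\{u^{h'}\to s\}$ is invariant under the unitary maps $\theta_t$, so the
determinant is constant along each curve. By \eqref{tel}, the integral of $\chi$ over
such a curve is
\[
\|\dot h\|\int_0^1\sum_n\chi(\theta_{n+t}h)\,dt=\|\dot h\|.
\]
Theorem \ref{thm:lap}(b) with $d=1$ gives the value of $C_-$.

It remains to show that $r$ is the transition rate. Choose $\varrho>0$ such that
$\chi_0(h+w')=1$ whenever $\operatorname{dist}_\cH(h,\cK_0)<\varrho$ and
$\sup|w_n'|\le\varrho$. Take the corresponding $\eta\le\eta_0$ and $l$ from Lemma
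\ref{l:inst}. From now on $w=w^\epsilon$. Call an integer $m$ \emph{regular} if
$\theta_mw\in\Omega_\epsilon(\rho+\eta)$ and
\[
|G(\theta_nw)|\ge\gamma^{T/2}\qquad\text{whenever }|n-m|\le L
\text{ and }\theta_nw\in\cC .
\]
By Lemma \ref{l:borell} and Theorem \ref{thm:lap}(c),
\begin{equation}\label{reg}
\PP(m\text{ is not regular})\le e^{-(I+c)/\epsilon}.
\end{equation}
Let $G_T(w)$ be the value of $G$ when the inputs with $|n|>T$ are set to zero. Lemma
\ref{l:loc}(iii) gives $|G-G_T|\le C\gamma^T$ on $\cO$. The event
\[
\mathcal A_n=\{\theta_nw\in\cC,\ G_T(\theta_nw)>0\}
\]
depends only on the inputs in $[n-T,n+T]$.

\begin{lemma}\label{l:dyn}
Let $m$ be regular, $|n-m|\le L$ and $\theta_nw\in\cC$. Then $|w_k|\le\delta/4$
whenever $|k-m|\le2L$ and $|k-n|\ge n_0$.

Let $u$ be an orbit which is in $\BB_-$ at a time $m_0\in[m-2L,n-T]$. If
$\mathcal A_n$ occurs, then $u_{n+T}\in\BB_+$. If not, then $u$ avoids $\BB_+$ on
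$[m_0,m+2L]$, and it is in $\BB_-$ on $[m_0,n-n_0]$ and on $[n+T,m+2L]$.
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{l:nbhd}. It implies that $u$ stays in $\BB_-$ until
time $n-n_0$. By contraction, $u_{n+k}$ is within $C\gamma^T$ of
$\tilde u_k(\theta_nw)$ for $|k|\le n_0$. At time $n+n_0$, the quantity $g$ of Lemma
\ref{l:exit} therefore has the sign of $G_T(\theta_nw)$, and
$|g|\ge\gamma^{T/2}/2$. So the orbit is in the corresponding ball by time $n+T$.
Quiet inputs keep an orbit in either ball, which gives the remaining claims.
\end{proof}

\begin{proposition}\label{p:rate}
\begin{enumerate}
\item[(a)] For intervals $\mathcal I$ of at most $L$ integers,
$\PP(\bigcup_{n\in\mathcal I}\mathcal A_n)=(|\mathcal I|+O(1))\,r$.
\item[(b)] Suppose that all integers in $[0,N]$ are regular, that
$|w_n|\le\delta/4$ on $[0,L]$, and that $u_0\in\BB_-$. Let
$\tau'=\min\{n\ge0:\mathcal A_n\text{ occurs}\}$. If $\min(\tau,\tau')\le N-T$, then
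$\tau'\le\tau\le\tau'+T$. Before time $\min(\tau,N-T)$, every excursion from $\BB_-$
lasts at most $5T$ steps.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By stationarity we may take $\mathcal I$ centred at $0$. Suppose that $0$ is
regular and that $\mathcal A_n$ occurs for some $n\in\mathcal I$. Since
$|w_0|>\delta/2$ on $\cC$, every $k\in[-L,L]$ with $\theta_kw\in\cC$ satisfies
$|k-n|<n_0$. By Lemma \ref{l:dyn}, the orbit started from $a_-$ at time $-2L$ reaches
$\BB_+$. The same lemma then forces $\mathcal A_k$ to occur for all these $k$. By
Lemma \ref{l:inst}, $\chi_0(\theta_kw)=1$ for one of them.

Let $X_k=\chi(\theta_kw)\one\{G(\theta_kw)\ge0\}$, and let $\mathcal I'$ be
$\mathcal I$ enlarged by $n_0$ on each side. By \eqref{tel}, whenever $0$ is regular,
\[
\sum_{k\in\mathcal I}X_k\le\one\Big\{\bigcup_{n\in\mathcal I}\mathcal A_n\Big\}
\le\sum_{k\in\mathcal I'}X_k .
\]
Take expectations, and use \eqref{reg} and $r\ge c\sqrt\epsilon\,e^{-I/\epsilon}$.

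(b) Let $m$ be the first time at which either $u_m\in\BB_+$, or $u$ has been outside
$\BB_-$ throughout $[m-3T,m]$. Then $L<m\le\tau$. We show that
\begin{equation}\label{imp}
m\le N\ \Longrightarrow\ \tau'\le m,\qquad\qquad
\tau'\le\min(m,N)\ \Longrightarrow\ \tau\le\tau'+T .
\end{equation}
Let $m\le N$. Since $m$ is regular, the window around it contains a bounded number of
non-quiet inputs. As $L/T\to\infty$, there are $5T$ consecutive quiet inputs in
$[m-L/2,m)$. By the definition of $m$, the orbit visits $\BB_-$ at a time $m_0$ which
is followed by at least $T$ of these inputs. Lemma \ref{l:inst} gives
$n\in[m_0+T,m]$ with $\chi_0(\theta_nw)=1$. If $\mathcal A_n$ did not occur, Lemma
\ref{l:dyn} would contradict the definition of $m$. So $\tau'\le m$.

Now let $\tau'\le\min(m,N)$. Then $\tau'>L$, and the orbit visits $\BB_-$ during
$[\tau'-5T,\tau'-T]$. Lemma \ref{l:dyn} gives $\tau\le\tau'+T$. This proves
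\eqref{imp}, from which both assertions follow.
\end{proof}

\subsection{The mean transition time and the invariant measure}
Let $\tau_*$ be the first integer time in $\BB_-\cup\BB_+$.

\begin{lemma}\label{l:return}
For each $\beta>0$ and all small $\epsilon$, we have
$\EE_x\tau_*\le CJ(x)+e^{\beta/\epsilon}$ for every $x\in H$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:tail}, the chain enters $\{\|x\|_H\le R\}$ in mean time at most
$CJ(x)$. Consider the limits of sequences $M(x_j,\zeta^j)$ with $\|x_j\|_H\le R$ and
$\zeta^j\to0$. By Proposition \ref{p:M}(iii) they form a compact set, and small
inputs take the whole ball close to it.

From each point of this set, a control of finite duration and of action less than
$\beta/2$ leads to the interior of $\BB_-\cup\BB_+$. Indeed, the zero control works
unless the orbit tends to $s$. In that case Proposition \ref{p:M}(iv) lets us move it
off the graph of $\Gamma(\cdot,0)$ at arbitrarily small cost, and Lemma \ref{l:exit}
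applies.

By compactness and the Cameron--Martin formula, from any point of the ball the chain
reaches $\BB_-\cup\BB_+$ in a bounded number of steps with probability at least
$e^{-2\beta/3\epsilon}$. Repeating these attempts proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EK}]
Part (iii) was proved above. Fix $t>0$. Divide $[0,t/r]$ into blocks of length $L$,
separated by gaps of length $2T+1$. The events that some $\mathcal A_n$ occurs in a
given block are independent. By Proposition \ref{p:rate}(a), each has probability
$(1+o(1))Lr$, and the gaps contribute $O(T/L)$ in total. Hence
$\PP(r\tau'>t)\to e^{-t}$. By \eqref{reg}, the hypotheses of Proposition
\ref{p:rate}(b) hold for $N=\lceil2t/r\rceil$ with probability tending to $1$. They
do not involve the initial point. So $\PP_x(r\tau>t)\to e^{-t}$ uniformly on
$\BB_-$.

For $N\in\mathbb N$ put $\mathsf m=\sup_{x\in\BB_-}\EE_x(\tau\wedge N)$. Apply the
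Markov property at time $\lceil t/r\rceil$, and again at the next visit to
$\BB_-\cup\BB_+$. Lemmas \ref{l:tail} and \ref{l:return}, with $\beta=I/2$, give
\[
\EE_x(\tau\wedge N-t/r)_+\le Ce^{I/2\epsilon}+\PP_x(\tau>t/r)\,\mathsf m .
\]
Taking $t=1$ gives $\mathsf m\le C/r$, uniformly in $N$. The same inequality for
large $t$ then shows that $r\tau$ is uniformly integrable as $\epsilon\to0$. This
proves (i).

Next, every excursion from $\BB_-$ begins with a non-quiet input. Around a regular
time there is a bounded number of these in $L$ steps. By Proposition \ref{p:rate}(b),
the fraction of $[0,\tau]$ spent outside $\BB_-$ is $O(T/L)$ with probability tending
to $1$. By uniform integrability, the mean time spent in $\BB_-$ before $\tau$ is
$(1+o(1))/r^-_\epsilon$, uniformly over initial points in $\BB_-$.

Run a stationary solution, and cut it after $\tau_*$ into alternating phases. A minus
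phase lasts from an entrance into $\BB_-$ until the next entrance into $\BB_+$, and a
plus phase is defined in the same way. Let $N_n^\pm$ count the phases begun before
time $n$, so that $|N_n^+-N_n^-|\le1$. By Lemmas \ref{l:tail} and \ref{l:return} and
part (i), the mean of $\tau_*$ and the mean remaining length of the phase in progress
at time $n$ are bounded in $n$. The strong Markov property gives
\[
n\,\nu_\epsilon(\BB_\pm)=(1+o(1))\,\frac{\EE N_n^\pm}{r_\epsilon^\pm}+O_\epsilon(1),
\qquad
n=(1+o(1))\sum_\pm\frac{\EE N_n^\pm}{r_\epsilon^\pm}+O_\epsilon(1).
\]
Here $o(1)$ tends to zero with $\epsilon$ uniformly in $n$, and $O_\epsilon(1)$ is
bounded in $n$. Letting $n\to\infty$ proves (ii).
\end{proof}

\appendix
\section{A bistable Burgers equation}

The following equation appears as a model of flame fronts, see \cite{BKS}.

\begin{proposition}
Let $\pi^2<\mu<4\pi^2$, and let $Q$ satisfy Assumption \ref{a:noise}, for instance
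$Q=\Id$. Then Theorem \ref{thm:EK} applies to
\[
\partial_tu=\Delta u+\tfrac12D(u^2)+\mu u+\sqrt{\epsilon Q}\,\partial_tW,
\qquad u(t,0)=u(t,1)=0 .
\]
\end{proposition}

\begin{proof}
We first put the equation in the form \eqref{spde}, using Hopf's device. Let
$\ell=\min(1/2,1/\mu)$. Let $\phi$ be the piecewise linear function which vanishes at
$0$ and $1$, has slope $-2\mu$ on $[\ell,1]$, and is linear on $[0,\ell]$. Then
$u-\phi$ solves \eqref{spde} with $\mathsf Lv=D(\phi v)+\mu v$ and some $f\in V^*$.
Moreover,
\[
\langle\mathsf Lv,v\rangle=\int_0^1(\mu+\tfrac12\phi')v^2
=\frac\mu\ell\int_0^\ell v^2\le\frac{\mu\ell}2\|v\|_V^2\le\tfrac12\|v\|_V^2 .
\]
Deterministic solutions are therefore bounded. Bounded solutions of a scalar
parabolic equation on an interval with Dirichlet conditions converge to equilibria
\cite{Zel,Mat}.

An equilibrium solves $u''+u(u'+\mu)=0$. Since $u'+\mu$ cannot change sign and $u'$
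vanishes somewhere, we have $u'+\mu>0$. The function $q=\log(1+u'/\mu)$ satisfies
\[
q'=-u,\qquad q''+\mu(e^q-1)=0 .
\]
So nonzero equilibria correspond to orbits of this oscillator which pass from one
turning point to another in time $1$. By Schaaf's theorem \cite{Sch}, the period of
$q''+g(q)=0$ has a positive derivative with respect to the energy if $g(0)=0$,
$g'>0$ and $5(g'')^2>3g'g'''$. This holds here, and the period increases from
$2\pi/\sqrt\mu$ to infinity. For $\pi^2<\mu<4\pi^2$ there are thus exactly two nonzero
equilibria, $a_+>0$ and $a_-<0$. Since the derivative of the period does not vanish,
zero is not an eigenvalue of their linearisations.

The linearisation at $s=0$ has the eigenvalues $\mu-k^2\pi^2$, so $s$ is a saddle. By
the comparison principle, the two branches of its unstable manifold converge
monotonically to $a_+$ and $a_-$. A one-signed perturbation cannot tend to zero if
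the principal eigenvalue is positive. Hence the principal eigenvalues at $a_\pm$ are
negative, and Assumption \ref{a:bi} holds.
\end{proof}

\end{document}
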